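\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}

\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\V{\mathbb V}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\F{\mathcal F}
\def\I{\mathcal I}

\begin{document}

\title[Kodaira dimension and universal coverings]
{The universal covering determines the Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that projective manifolds with biholomorphic, or merely bimeromorphic, universal coverings have the same Kodaira dimension, and that the Iitaka fibration can be read off from the covering. The universal covering of a non-uniruled projective manifold turns out to be bimeromorphic to a product $\C^r\times Y$ exactly when a finite \'etale covering is birational to an abelian scheme of relative dimension at least $r$. We also show that a homogeneous universal covering is the product of a flag manifold, an affine space and a bounded symmetric domain. The proofs use the recent solutions of the abundance and abelianity conjectures.
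\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

By the uniformization theorem, a compact Riemann surface has Kodaira dimension $-\infty$, $0$ or $1$ according to whether it is covered by the sphere, the plane or the disc $\mathbb D$. It has been conjectured that, in every dimension, compact K\"ahler manifolds with biholomorphic universal coverings have the same Kodaira dimension, see \cite{Choblet}. The difficulty is that the two groups of deck transformations may be unrelated subgroups of an infinite-dimensional group, so that nothing forces them to preserve a common metric or a common foliation. Without the K\"ahler assumption the statement is false: $\C\times\mathbb D$ covers both Inoue surfaces, with $\kappa=-\infty$, and products of curves with $\kappa=1$.

The main result of this paper, Theorem \ref{TI:C}, is a proof of the conjecture for projective manifolds. We reach it through the study of the Euclidean factors of the universal covering.

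Manifolds are connected, and $\widetilde X$ is the universal covering of $X$. Meromorphic maps are understood in the sense of Remmert: the graph is a proper modification of the source. In particular, birational projective manifolds have bimeromorphic universal coverings. If $X$ is projective and $\kappa(X)\ge0$, we call \emph{pluricanonical function} a quotient of two pluricanonical forms of the same weight on $X$, and also its pull-back to $\widetilde X$. The common level sets of these functions define a singular foliation of codimension $\kappa(X)$ on $\widetilde X$, the \emph{Iitaka foliation}. It is the lift of the Iitaka fibration of $X$.

\subsection{Previous results}
We first review the results which motivate our statements, and the two on which they depend.

\subsubsection{Foliations with vanishing Chern classes}
Lieberman \cite{Lieberman} showed that the vector fields of a non-uniruled projective manifold $X$ come from an abelian factor of a finite \'etale covering. Pereira and Touzet \cite{PT} considered, more generally, a foliation of dimension $r$ on $X$ with $c_1=c_2=0$. They proved that it induces a splitting $\widetilde X\simeq\C^r\times Y$, and that it is tangent to a meromorphic fibration by abelian varieties on a finite \'etale covering. For K\"ahler manifolds see \cite{DPPT}. In these results the Euclidean direction is preserved by the deck transformations. We will have to do without this invariance.

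\subsubsection{Prescribed universal coverings}
Iitaka conjectured that a compact K\"ahler manifold covered by $\C^n$ is finitely covered by a torus. Nakayama \cite{Nakayama} deduced the projective case from abundance, and Claudon, H\"oring and Koll\'ar \cite{CHK} extended this to quasi-projective universal coverings. Semialgebraic universal coverings are classified in \cite{OAsemi}. When $K_X$ is ample, the group $\Aut^0(\widetilde X)$ is described by Nadel \cite{Nadel} and Frankel \cite{Frankel}. As for the conjecture above, Choblet \cite{Choblet} has recently treated K\"ahler threefolds of Kodaira dimension zero.

\subsubsection{Abundance and abelianity}
All our theorems rest on the following statement, which we quote from two recent preprints. The first item is the existence of good minimal models established in \cite{OAabund}, combined with \cite{BDPP}. The second is proved in \cite{OAabel}.

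\begin{thm}\label{T:input}
Let $X$ be a projective manifold.
\begin{enumerate}
\item If $X$ is not uniruled, then it is birational to a projective variety with terminal singularities and semiample canonical divisor. If $K_X$ is nef, then it is semiample.
\item If $\kappa(X)=0$, then $\pi_1(X)$ is virtually abelian.
\end{enumerate}
\end{thm}

Each of the next subsections presents the result of one section of the paper.

\subsection{Structure theorem}
Let $X$ be a non-uniruled projective manifold. On a smooth birational model where the Iitaka fibration is a morphism, let $H(X)\subset\pi_1(X)$ be the image of the fundamental group of a general fiber. This is a normal subgroup, and it is virtually abelian by Theorem \ref{T:input}. We set
\[
a(X)=\tfrac12\rank H(X).
\]
This number is invariant under birational maps and finite \'etale coverings.

\begin{THM}\label{TI:A}
Let $X$ be a non-uniruled projective manifold. Then a finite \'etale covering of $X$ is birational to an abelian scheme $\A\to X_0$ of relative dimension $a(X)$ over a non-uniruled projective manifold $X_0$ with $H(X_0)$ finite. The Iitaka fibration of $\A$ is the composition of $\A\to X_0$ with that of $X_0$, and $\widetilde X$ is bimeromorphic to $\C^{a(X)}\times\widetilde X_0$.
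\end{THM}

This is a variant of a theorem of Koll\'ar \cite[Theorem 6.3]{Kollar}, which deals with fibrations whose fibers are, birationally, \'etale quotients of abelian varieties.

\subsection{Entire deformations of the identity}
An \emph{entire deformation of the identity} of a complex manifold $M$ is a meromorphic map $\Theta:\C\times M\dashrightarrow M$ with $\Theta(0,\cdot)=\mathrm{id}$. The flow of a complete holomorphic vector field is an example. The analytic core of the paper is the following substitute for Lieberman's theorem on the universal covering.

\begin{THM}\label{TI:B}
Let $X$ be a non-uniruled projective manifold and let $\Theta$ be an entire deformation of the identity of $\widetilde X$. Then $\varphi(\Theta(t,x))=\varphi(x)$ for every pluricanonical function $\varphi$.
\end{THM}

No relation between $\Theta$ and the deck transformations is assumed. Notice that the base of the Iitaka fibration need not be hyperbolic in any sense, as elliptic surfaces over $\P^1$ already show.

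\subsection{Invariance of the Kodaira dimension}
Theorems \ref{TI:A} and \ref{TI:B} describe the Iitaka foliation in terms of $\widetilde X$ alone, and give our main result.

\begin{THM}\label{TI:C}
Let $X$ and $X'$ be projective manifolds with bimeromorphic universal coverings. Then $\kappa(X)=\kappa(X')$. If this number is non-negative, every bimeromorphic map $\widetilde X'\dashrightarrow\widetilde X$ sends the Iitaka foliation to the Iitaka foliation.
\end{THM}

\subsection{Euclidean factors}
We can also say when the splitting found in \cite{PT} exists, up to bimeromorphic equivalence.

\begin{THM}\label{TI:D}
For a non-uniruled projective manifold $X$ and an integer $r\ge0$, the following are equivalent.
\begin{enumerate}
\item $\widetilde X$ is bimeromorphic to $\C^r\times Y$ for some complex manifold $Y$.
\item A finite \'etale covering of $X$ is birational to an abelian scheme of relative dimension at least $r$ over a projective manifold.
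\item $a(X)\ge r$.
\end{enumerate}
\end{THM}

The example in \S\ref{S:example} shows that ``birational'' cannot be replaced by ``isomorphic'', even if $\widetilde X$ is biholomorphic to $\C^r\times Y$.

\subsection{Homogeneous coverings}
Our last result extends the list sphere, plane, disc to all dimensions. The group which appears in it is not assumed to be a Lie group.

\begin{THM}\label{TI:E}
Let $X$ be a projective manifold. If the group of biholomorphisms of $\widetilde X$ acts transitively, then $\widetilde X\simeq P\times\C^a\times\Omega$, where $P$ is a rational homogeneous projective manifold and $\Omega$ is a bounded symmetric domain.
\end{THM}

\section{Structure theorem}

\subsection{Abelian schemes}
The following lemma is known, see \cite[5.9]{Kollar}.

\begin{lemma}\label{L:scheme}
If $\A\to T$ is an abelian scheme of relative dimension $r$ over a projective manifold, then $\widetilde\A\simeq\C^r\times\widetilde T$ and $\kappa(\A)=\kappa(T)$.
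\end{lemma}
\begin{proof}
Choose a polarization. The pull-back of $\A$ to $\widetilde T$ is induced from the universal family over the Siegel space, whose bundle of Lie algebras is trivial. The exponential map gives the first assertion.

After a finite \'etale covering of $T$, the family is induced by a morphism to a fine moduli space with level structure. Let $T\to T_1$ be its Stein factorization and $G$ a general fiber. The moduli space is a free quotient of a bounded domain, so $T_1$ is of general type. The general fiber of $\A\to T_1$ is the product of $G$ and an abelian variety. The Kodaira dimension is additive over a base of general type \cite{Viehweg}, hence
$\kappa(\A)=\kappa(G)+\dim T_1=\kappa(T)$.
\end{proof}

\subsection{Fibers of the Iitaka fibration}

\begin{lemma}\label{L:aut}
Let $V$ be a projective variety with canonical singularities and $K_V\sim_\Q0$. Then $\Aut^0(V)$ is an abelian variety, and its action on the Albanese variety defines an isogeny $\Aut^0(V)\to\Alb(V)$.
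\end{lemma}
\begin{proof}
As $V$ is not uniruled, $\Aut^0(V)$ is an abelian variety. The kernel is finite by the theorem of Nishi and Matsumura \cite{Matsumura}. By \cite[Theorem 8.3]{Kawamata85}, the Albanese morphism becomes the projection of a product after base change by an isogeny. A vector field on $\Alb(V)$ lifts to this product, and the average of the lift over the kernel of the isogeny descends to $V$. This proves surjectivity.
\end{proof}

\subsection{Proof of Theorem \ref{TI:A}}\label{S:proofA}
Write $a=a(X)$ and $H=H(X)$.

\medskip\noindent\emph{Step 1: preparation.}
Let $\Lambda\subset H$ be a characteristic free abelian subgroup of finite index. After a finite \'etale covering we may assume that $\pi_1(X)$ acts trivially on $\Lambda/3\Lambda$ by conjugation. Then $H$ acts on $\Lambda$ through a finite subgroup of a torsion-free group. Thus $\Lambda$ is central in $H$, and $\dim H_1(H,\Q)=2a$.

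Let $X_{\min}$ be a model given by Theorem \ref{T:input} and $X_{\min}\to S$ its Iitaka fibration. We replace $X$ by a resolution of $X_{\min}$ which is an isomorphism over the smooth locus. Let $V$ be the generic fiber of $X_{\min}\to S$, a variety over $K=\C(S)$, and let $A=\Aut^0(V)$. By Lemma \ref{L:aut}, $A$ is an abelian variety over $K$ isogenous to $\Alb(V)$. Choose a smooth Zariski open subset $U\subset S$ over which $X\to S$ is smooth and $A$ extends to an abelian scheme. Canonical singularities are rational, so we may identify the local systems
\[
\V_s=H_1(A_s,\Q)\simeq H_1(X_s,\Q),\qquad s\in U.
\]

\medskip\noindent\emph{Step 2: the part of $A$ which does not degenerate on $X$.}
Let $X_U\subset X$ be the preimage of $U$, and let $N$ be the kernel of $\pi_1(X_U)\to\pi_1(X)$. The local system $\V$ is semisimple \cite[\S4.2]{Deligne} and the image of $N$ in $\pi_1(U)$ is normal. Hence $N$ acts semisimply, and $\V=\V^N\oplus\V'$, where $\V'$ is spanned by the vectors $gv-v$ with $g\in N$. The projector onto $\V^N$ is central in the algebra of endomorphisms of $\V$, and is therefore of Hodge type $(0,0)$. By \cite[\S\S4.2, 4.4]{Deligne} there is an abelian subscheme $B\subset A$ with $H_1(B_s,\Q)=\V_s^N$. The surjection $\V_s\to H_1(H,\Q)$ is equivariant and $N$ acts trivially on its target, so it vanishes on $\V'_s$. Consequently
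\begin{equation}\label{E:dimB}
\dim B_s\ge a.
\end{equation}

The monodromy of $B\times_UX_U$ factors through $\pi_1(X)$. Its period map is thus defined on the complement of an analytic subset of $\widetilde X$. The Siegel space is isomorphic to a bounded convex domain, so this map extends to $\widetilde X$. It follows that $B\times_UX_U$ extends to a polarized abelian scheme $\B\to X$.

\medskip\noindent\emph{Step 3: splitting off $B$.}
The Albanese torsor of $V$ has finite order. A multiple of the Albanese morphism is therefore a $K$-morphism $V\to\Alb(V)$, equivariant for a homomorphism $B\to\Alb(V)$ with finite kernel. By Poincar\'e reducibility we obtain an integer $n>0$ and a $K$-morphism $\sigma:V\to B$ such that
\[
\sigma(b\cdot x)=\sigma(x)+nb\qquad(b\in B).
\]
We regard $\sigma$ as a rational section of $\B\to X$. It is regular, because $X$ is smooth and the fibers of $\B$ contain no rational curves. Thus $\{b\in\B:nb=\sigma\}$ is finite and \'etale over $X$. Let $X'$ be one of its connected components.

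Over $K$ we have an isomorphism
\[
\{(x,b)\in V\times B:\sigma(x)=nb\}\longrightarrow\sigma^{-1}(0)\times B,\qquad(x,b)\longmapsto((-b)\cdot x,b).
\]
So $X'$ is birational over $S$ to $W\times_KB$ for a component $W$ of $\sigma^{-1}(0)$. Since $B\cdot W=V$, the variety $W$ meets the smooth locus of $V$. Let $X_0$ be a resolution of its closure in $X$. Then $X'$ is birational over $S$ to the abelian scheme $\A=\B\times_XX_0$.

\medskip\noindent\emph{Step 4: conclusion.}
The Iitaka fibration of $\A$ is the Stein factorization of $\A\to S$. Its general fiber is $B_s\times W_s$, where $W_s$ is a connected component of a general fiber of $X_0\to S$. In particular $\kappa(W_s)=0$. Lemma \ref{L:scheme} gives $\kappa(X_0)=\dim S$, so the $W_s$ are the fibers of the Iitaka fibration of $X_0$.

The zero section shows that $\pi_1(\A)=\pi_1(B_s)\rtimes\pi_1(X_0)$. Hence $H(\A)$ is an extension of $H(X_0)$ by $\pi_1(B_s)$. As it has rank $2a$, inequality \eqref{E:dimB} is an equality and $H(X_0)$ is finite. The description of $\widetilde X$ follows from Lemma \ref{L:scheme}. \qed

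\section{Entire deformations of the identity}

In \cite{PT} the Euclidean leaves are shown to lie in the fibers of a Shafarevich map because its target is of general type, hence measure hyperbolic. Our Shafarevich variety may well be rational. What replaces the negativity of the target is the fact that an entire deformation carries along the compact fibers, so that pluricanonical forms can be integrated over them.

\subsection{A Schwarz lemma}
We need a version of the lemma of Kobayashi and Ochiai \cite{KO} for unbounded volume forms. We denote the Lebesgue measure by $d\lambda$.

\begin{lemma}\label{L:schwarz}
Let $Z\subset\P^l$ be a projective manifold of dimension $k\ge1$, and let $\mu$ be a non-zero positive measure on $Z$ with density in $L^p$ for some $p>1$. Let $D\subset\C^{k-1}$ be a polydisc and $m$ a positive integer. Let $g_0,\dots,g_l$ be holomorphic functions on $\C\times D$ such that $h=[g_0:\dots:g_l]$ is a meromorphic map to $Z$ of generic rank $k$. Then there is no constant $C$ such that, almost everywhere,
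\begin{equation}\label{E:schwarz}
\Big(\sum|g_i|^2\Big)^{1/m}d\lambda\le C\,h^*\mu .
\end{equation}
\end{lemma}
\begin{proof}
Assume \eqref{E:schwarz}. Put $v=\frac1m\log\sum|g_i|^2$ and $O=\{v>-\infty\}$. On $O$ the map $h$ is holomorphic and $dd^cv=h^*\omega$, where $\omega$ is a multiple of the Fubini--Study form. By Ko\l odziej's theorem \cite{Kolodziej} there are a constant $c_0>0$ and a continuous $\omega$-plurisubharmonic function $\rho$ on $Z$ with $(\omega+dd^c\rho)^k=c_0\mu$.

The function $u=v+\rho\circ h$ is continuous and plurisubharmonic on $O$, and $e^u$ extends continuously by zero to $\C\times D$. We have $(dd^cu)^k=c_0h^*\mu$ wherever $h$ is a local biholomorphism, that is, on an open set of full measure. Since $\rho$ is bounded, \eqref{E:schwarz} gives a constant $c>0$ with
\[
(dd^cu)^k\ge c\,e^ud\lambda\qquad\text{on }O.
\]
Choose coordinates $w$ in which $D$ contains the closed unit polydisc. On $P_R=\{|t|<R,\ |w_j|<1\}$ set
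\[
p_R=\log\frac{R^2}{(R^2-|t|^2)^2}+\sum_{j=1}^{k-1}\log\frac1{(1-|w_j|^2)^2}+c_1 ,
\]
where $c_1$, which does not depend on $R$, is chosen so that $(dd^cp_R)^k=c\,e^{p_R}d\lambda$. The function $p_R$ is bounded from below and tends to $+\infty$ at the boundary. So the open set $O_R=\{u>p_R\}$ is relatively compact in $O\cap P_R$. The comparison principle \cite{BT} yields
\[
c\int_{O_R}e^ud\lambda\le\int_{O_R}(dd^cu)^k\le\int_{O_R}(dd^cp_R)^k=c\int_{O_R}e^{p_R}d\lambda .
\]
Hence $O_R$ is empty. Letting $R\to\infty$ we find $u=-\infty$ on an open set, which is absurd.
\end{proof}

The measures to which we will apply it are provided by the next lemma.

\begin{lemma}\label{L:Lp}
Let $\gamma:X_0\to Z$ be a surjective morphism of projective manifolds and $\nu$ a continuous non-negative volume form on $X_0$. Then $\gamma_*\nu$ has density in $L^p$ for some $p>1$.
\end{lemma}
\begin{proof}
Fix K\"ahler metrics and let $\psi$ be the density. Let $e$ be a non-zero section of a hermitian line bundle on $Z$ which vanishes on the critical values of $\gamma$. By the Nullstellensatz, the norm $J$ of $\bigwedge^{\dim Z}d\gamma$ satisfies $J\ge c|e\circ\gamma|^q$ for some $c,q>0$. The smooth fibers have constant volume, so the coarea formula gives
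$\psi(z)\le C\int_{\gamma^{-1}(z)}J^{-2}\le C'|e(z)|^{-2q}$.
Therefore
\[
\int_Z\psi^{1+\varepsilon}\le C''\int_{X_0}|e\circ\gamma|^{-2q\varepsilon}\,\nu,
\]
and this is finite for small $\varepsilon>0$.
\end{proof}

\subsection{Shafarevich map}\label{S:shaf}
Let $X$ be a non-uniruled projective manifold, let $X_0$ be given by Theorem \ref{TI:A}, and set
\[
M=\C^a\times\widetilde X_0,\qquad a=a(X).
\]
After blowing up $X_0$ we may assume that its Shafarevich map \cite{Campana,Kollar} is a morphism with connected fibers $\gamma:X_0\to Z$ onto a projective manifold. Recall its defining property: an irreducible subvariety through a very general point lies in a fiber if and only if the fundamental group of its normalization has finite image in $\pi_1(X_0)$. Let $k=\dim Z$, let $d=\dim X_0-k$, and let $\pi:M\to Z$ be the induced map.

If $F$ is a general fiber of $\gamma$, the connected components $F'$ of its preimage in $\widetilde X_0$ are compact. We call the submanifolds $\{z\}\times F'$ the \emph{compact fibers} of $M$. Every compact irreducible subvariety of $M$ through a very general point is contained in a compact fiber.

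Since $H(X_0)$ is finite, $\gamma$ factors rationally through the Iitaka fibration of $X_0$. So, if $L$ is a very ample line bundle on $Z$, there are an integer $m>0$ and a non-zero section
\begin{equation}\label{E:section}
s\in H^0(X_0,mK_{X_0}-\gamma^*L).
\end{equation}

\subsection{Tangency to the fibers}

\begin{prop}\label{P:tangent}
Every entire deformation $\Theta$ of the identity of $M$ satisfies $\pi(\Theta(t,x))=\pi(x)$.
\end{prop}
\begin{proof}
We may assume $k\ge1$. Let $\Delta\subset\C^a\times Z$ be a small ball around a general point, and let $\F$ be a connected component of its preimage in $M$. Then $\F\to\Delta$ is a proper submersion whose fibers $\F_w$ are compact fibers of $M$.

The map $(t,x)\mapsto(t,\Theta(t,x))$ is a local biholomorphism at a general point, because $\Theta(0,\cdot)=\mathrm{id}$. So for very general $(t,w)$ the image of $\{t\}\times\F_w$ is a compact irreducible subvariety of dimension $d$ through a very general point of $M$. It is therefore a compact fiber. It follows that $\pi\circ\Theta$ descends to a meromorphic map
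\[
h:\C\times\Delta\dashrightarrow Z
\]
of generic rank $k$. Assume, for a contradiction, that $h$ depends on $t$.

Take a general point $(t_0,x_0)\in\C\times\F$, lying over $(t_0,w_0)$. As $\partial h/\partial t\neq0$ there, we can find a polydisc $D\subset\Delta$ of dimension $k-1$, centered at $w_0$, such that $h|_{\C\times D}$ is a local biholomorphism at $(t_0,w_0)$. From now on $h$ denotes this restriction. Let $\F_D$ be the part of $\F$ over $D$. Composing $\Theta$ with the projection $M\to X_0$ we get a meromorphic map
\[
G:\C\times\F_D\dashrightarrow X_0
\]
which lies over $h$ and is a local biholomorphism at $(t_0,x_0)$. By our general choice, the section $s$ of \eqref{E:section} does not vanish at $G(t_0,x_0)$.

The graph of $G$ maps properly and generically finitely onto an irreducible analytic subset of $\C\times D\times X_0$. Let $\delta$ be the degree of this map. For almost all $(t,w)$, the map $G$ sends $\{t\}\times\F_w$ onto $\gamma^{-1}(h(t,w))$ with degree $\delta$.

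Let $\ell_0,\dots,\ell_l$ be a basis of $H^0(Z,L)$, and put
\[
s_i=s\cdot\gamma^*\ell_i\in H^0(X_0,mK_{X_0}),\qquad\nu=\Big(\sum|s_i|^2\Big)^{1/m},\qquad\mu=\gamma_*\nu .
\]
Here $\nu$ is a continuous volume form, so Lemma \ref{L:Lp} applies to $\mu$. By a change of variables on the fibers we have, almost everywhere on $\C\times D$,
\begin{equation}\label{E:fiber}
\int_{\F_w}G^*\nu=\delta\,h^*\mu .
\end{equation}

After shrinking $D$, choose a chart $D\times Q\subset\F_D$ over $D$ centered at $x_0$, where $Q$ is the unit polydisc of $\C^d$. The forms $G^*s_i$ are holomorphic, since the indeterminacy set of $G$ has codimension at least two. On $\C\times D\times Q$ write
\[
G^*s_i=f_i(t,w,y)\,(dt\wedge dw\wedge dy)^{\otimes m},\qquad g_i(t,w)=f_i(t,w,0).
\]
The $g_i$ are holomorphic on the whole of $\C\times D$, they do not all vanish at $(t_0,w_0)$, and $h=[g_0:\dots:g_l]$. The function $(\sum|f_i|^2)^{1/m}$ is plurisubharmonic in $y$. The mean value inequality on $Q$ and \eqref{E:fiber} give
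\[
\Big(\sum|g_i|^2\Big)^{1/m}d\lambda\le C\int_QG^*\nu\le C\delta\,h^*\mu,
\]
with a constant $C$ which depends only on the dimensions. This contradicts Lemma \ref{L:schwarz}. Hence $\pi\circ\Theta$ is independent of $t$ on $\C\times\F$, and so on $\C\times M$.
\end{proof}

\subsection{Proof of Theorem \ref{TI:B}}
Entire deformations of the identity can be conjugated by bimeromorphic maps. By Theorem \ref{TI:A} we may therefore replace $\widetilde X$ by $M$, and assume that $\varphi$ is a pluricanonical function of $X_0$.

Let $F'$ be a general compact fiber of $M$, and $F\subset X_0$ its image. By Proposition \ref{P:tangent}, $\Theta$ followed by the projection to $X_0$ restricts to a meromorphic map $\theta:\C\times F'\dashrightarrow F$. The map $(t,x)\mapsto(t,\theta(t,x))$ is generically finite, of some degree $\delta$.

Let $\eta\in H^0(F,jK_F)$. The tensor $\theta^*\eta$ is holomorphic on $\C\times F'$, and its restrictions $\eta_t$ to the slices $\{t\}\times F'$ form an entire curve in the finite-dimensional space $H^0(F',jK_{F'})$. For almost all $t$ we have
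\[
\int_{F'}|\eta_t|^{2/j}=\delta\int_F|\eta|^{2/j}.
\]
This curve is thus bounded, and it is constant by Liouville's theorem. Since $F$ has trivial normal bundle, $\varphi|_F$ is a quotient of two such forms $\eta$. Hence $\varphi\circ\theta$ does not depend on $t$. \qed

\section{Invariance of the Kodaira dimension}

This section contains the proof of Theorem \ref{TI:C}. Let $\Psi:\widetilde X'\dashrightarrow\widetilde X$ be bimeromorphic.

\subsection{The uniruled case}
Assume that $X'$ is uniruled. Rational curves lift to coverings, so there is one through every point of $\widetilde X'$. Their images under $\Psi$ cover a dense open subset of $\widetilde X$. Hence $X$ is uniruled, and $\kappa(X)=\kappa(X')=-\infty$. By symmetry we may assume that neither manifold is uniruled. Both Kodaira dimensions are then non-negative by Theorem \ref{T:input}.

\subsection{Proof of Theorem \ref{TI:C}}
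Apply Theorem \ref{TI:A} to $X'$, and replace $\widetilde X'$ by $M'=\C^{a'}\times\widetilde X'_0$. As $H(X'_0)$ is finite, a general leaf of the Iitaka foliation of $M'$ has the form $\C^{a'}\times W$, where $W$ is a compact manifold with $\kappa(W)=0$. Let $\varphi=s_1/s_2$ be a pluricanonical function of $X$. We claim that $\varphi\circ\Psi$ is constant on such a leaf.

For $e\in\C^{a'}$, the translations by $te$ form an entire deformation of the identity of $M'$. Theorem \ref{TI:B}, applied to its conjugate by $\Psi$, shows that $\varphi\circ\Psi$ is constant in the direction of $\C^{a'}$.

On the other hand, $\Psi^*s_1$ and $\Psi^*s_2$ are holomorphic pluricanonical forms on $M'$. The submanifold $\{z\}\times W$ has trivial normal bundle, so they restrict to pluricanonical forms on $W$. These are proportional because $\kappa(W)=0$, and the claim follows.

Thus $\Psi$ sends the Iitaka foliation of $X'$ into that of $X$. The same holds for $\Psi^{-1}$, so the two foliations correspond. Their codimensions are $\kappa(X')$ and $\kappa(X)$. \qed

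\section{Euclidean factors}

\subsection{Proof of Theorem \ref{TI:D}}
Theorem \ref{TI:A} shows that (3) implies (2), and Lemma \ref{L:scheme} that (2) implies (1).

Assume (1). With the notation of \S\ref{S:shaf}, let $\Psi:\C^r\times Y\dashrightarrow M$ be bimeromorphic. Proposition \ref{P:tangent}, applied to the conjugates of the translations, shows that $\pi\circ\Psi$ is constant in the direction of $\C^r$. Let $(z,y)$ be a general point. The strict transform of the compact fiber through $\Psi(z,y)$ is compact and irreducible of dimension $d$, so it lies in $\{z\}\times Y$. The map $\pi\circ\Psi$ is constant on it as well. Hence the kernel of $d(\pi\circ\Psi)$ at $(z,y)$ has dimension at least $r+d$. The kernel of $d\pi$ at a general point has dimension $a+d$, and so $r\le a$. \qed

\subsection{Example}\label{S:example}
Let $E=\C/\Lambda$ be an elliptic curve and $p\in\C\setminus\Lambda$. Let $X$ be the blow-up of $E^3$ along the disjoint curves $E\times\{0\}\times\{0\}$ and $\{0\}\times E\times\{p\}$. Then $\widetilde X$ is the blow-up of $\C^3$ along
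\[
(\C\times\Lambda\times\Lambda)\cup(\Lambda\times\C\times(p+\Lambda)).
\]
Choose an entire function $\alpha$ equal to $0$ on $\Lambda$ and to $\pi/2$ on $p+\Lambda$. The automorphism of $\C^3$ which rotates $(z_1,z_2)$ through the complex angle $\alpha(z_3)$ sends this center to $\C\times\Lambda\times(\Lambda\cup(p+\Lambda))$. Therefore $\widetilde X\simeq\C\times Y$, where $Y$ is the blow-up of $\C^2$ along a discrete set.

Yet no finite \'etale covering of $X$ is an abelian scheme of positive relative dimension. Indeed, since $\kappa(X)=0$, the proof of Lemma \ref{L:scheme} shows that a further covering would be a product with an abelian variety, and would carry a non-zero vector field. This field would come from a constant vector field on $\C^3$ tangent to both families of lines, which is impossible.

\section{Homogeneous coverings}

In this section $X$ is a projective manifold such that $\Aut(\widetilde X)$ acts transitively. A singular foliation on $\widetilde X$ which is invariant under this group is then smooth.

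\subsection{The non-uniruled case}

\begin{prop}\label{P:homog}
If $X$ is not uniruled, then a finite \'etale covering of $X$ is an abelian scheme over a compact quotient of a bounded symmetric domain $\Omega$. In particular $\widetilde X\simeq\C^a\times\Omega$.
\end{prop}
\begin{proof}
By homogeneity $X$ contains no rational curve. So $K_X$ is nef, and semiample by Theorem \ref{T:input}. By Theorem \ref{TI:C} the Iitaka foliation is invariant under $\Aut(\widetilde X)$, so it comes from a smooth foliation $\I$ on $X$. The general leaf of $\I$ is compact with trivial holonomy. By \cite{Pereira} all the leaves are compact with finite holonomy.

A general leaf has torsion canonical bundle. By \cite{Beauville} its universal covering is $\C^q\times W$, with $W$ compact and $\Aut(W)$ countable. This covering is homogeneous, since the stabilizer of a leaf in $\Aut(\widetilde X)$ acts transitively on that leaf. Its automorphisms permute the slices $\{z\}\times W$, so $W$ is homogeneous, hence a point. By Reeb stability, every leaf of $\I$ has a saturated neighborhood with a finite \'etale covering which is a smooth family of tori over a ball.

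The first rational homology groups of these tori form a local system on $X$. It has an invariant lattice, because it has one over the Zariski open set where the Iitaka fibration is smooth. After a finite \'etale covering its monodromy group is torsion-free. Then the leaves of $\I$ are tori.

Now run the construction of \S\ref{S:proofA} with $X_{\min}=X$. The pull-back of $\V$ extends to $X$, so $N$ acts trivially and $B=A$. On the covering $X'$ we get a section $b$ of the pull-back of $\B$, which maps a general leaf isomorphically onto the corresponding $B_s$. Consider any leaf in $X'$, with holonomy group $G$. It has a neighborhood $\mathcal T/G$, where $\mathcal T\to\Delta$ is a smooth family of tori over a ball, and $G$ acts freely on $\mathcal T$ and faithfully on $\Delta$, fixing the origin. The pull-back of $\B$ to $\mathcal T$ comes from a family $\B_\Delta\to\Delta$, and $b$ defines a map $\mathcal T\to\B_\Delta$ over $\Delta$. It is an isomorphism on the general fiber. Hence it is an isomorphism on the homology of every fiber, and so it is an isomorphism. The zero set of $b$ is then a $G$-invariant section of $\mathcal T\to\Delta$, whose point over the origin is fixed by $G$. Thus $G$ is trivial, and $X'$ is an abelian scheme over $X_0=\{b=0\}$, with the leaves of $\I$ as fibers.

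By Lemma \ref{L:scheme}, $X_0$ is of general type. It contains no rational curve, so $K_{X_0}$ is ample \cite{Kawamata91}. Moreover $\Aut(\widetilde X)$ acts transitively on the space of leaves $\widetilde X_0$. By \cite{Nadel,Frankel}, $\Aut(\widetilde X_0)$ is a Lie group acting properly, and $\widetilde X_0\simeq\Omega\times Y$, where $\Omega$ is a bounded symmetric domain and the identity component acts trivially on $Y$. Transitivity forces $Y$ to be a point. The last assertion follows from Lemma \ref{L:scheme}.
\end{proof}

\subsection{Proof of Theorem \ref{TI:E}}
The fiber of the rational quotient of $X$ through a very general point consists of the points joined to it by chains of rational curves. It is simply connected, and the same description holds for its lifts to $\widetilde X$. So the foliation defined by the rational quotient lifts to a foliation invariant under $\Aut(\widetilde X)$, and is smooth. By \cite[Corollary 2.11]{Horing} it is given by a submersion $X\to R$ with rationally connected fibers. The projective manifold $R$ is not uniruled \cite{GHS}, and $\widetilde X=X\times_R\widetilde R$.

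The group $\Aut(\widetilde X)$ acts transitively on $\widetilde R$, so $\widetilde R\simeq\C^a\times\Omega$ by Proposition \ref{P:homog}. The fibers of $\widetilde X\to\widetilde R$ are all isomorphic to one manifold $P$, on which $\Aut(P)$ acts transitively. Being simply connected, $P$ is rational homogeneous by the Borel--Remmert theorem. By the Fischer--Grauert theorem, $\widetilde X\to\widetilde R$ is a holomorphic fiber bundle, with the complex Lie group $\Aut(P)$ as structure group. Its base is Stein and contractible, so it is trivial \cite{Grauert}. \qed

\subsection{A final remark}
We have not proved the conjecture for compact K\"ahler manifolds which are not projective. Projectivity is used in an essential way in Theorem \ref{TI:A}, through minimal models and the construction of $\sigma$. For K\"ahler manifolds one should expect smooth torus fibrations without sections in place of abelian schemes.

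\end{document}
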